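\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Question}{Open problem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\GG{\mathbb G}
\newcommand\X{\mathcal X}
\newcommand\Cl{\mathcal C}
\newcommand\D{\mathcal D}
\newcommand\T{\mathcal T}
\newcommand\lr{\leftrightarrow}
\newcommand\dd{\mathrm d}

\title{Super-Brownian limits for the critical FK-Ising model and its incipient infinite cluster in dimensions $d\geq 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
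We study the critical nearest-neighbour FK-Ising model on $\Z^d$ for every $d\geq6$, that is, at and above its upper critical dimension. We find the exact asymptotics of all $k$-point connection probabilities, and prove that large clusters and the incipient infinite cluster converge, as measures, to super-Brownian limits. Exact asymptotics for the one-arm probability and the volume tail follow.

When $d=6$ we compute the logarithmic corrections together with their amplitudes. For instance, the cluster $\Cl$ of the origin satisfies
\[
\phi_{\beta_c}[|\Cl|\geq m]\sim 2^{1/4}\pi A^{3/4}\,m^{-1/2}(\log m)^{1/4},
\]
where $A$ is the amplitude of the two-point function. The proof uses no lace expansion and no small parameter.
\end{abstract}

\section{Introduction}

In high dimensions, a large critical percolation cluster should resemble a critical branching random walk. Aizenman and Newman \cite{AN} predicted that the probability that $k$ distant points lie in one cluster is a sum over trees of products of two-point functions, with a constant factor at each branch point. Hara and Slade \cite{HS} conjectured that large clusters rescale to \emph{super-Brownian motion}, and proved the first results in this direction.

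For Bernoulli percolation these questions were recently settled by Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS}, by Blanc-Renaudie and Hutchcroft \cite{BH}, and by Cabezas, Croydon, Fribergh and Kawamoto \cite{CCFK}. These works rely on independence and on two-point estimates which, for the nearest-neighbour model, come from the lace expansion and require $d\geq11$. At the upper critical dimension, Hutchcroft \cite{Hut} obtained a super-Brownian limit with logarithmic corrections for long-range percolation. Gao \cite{Gao} determined the logarithmic correction to the one-arm probability of metric-graph loop soups in dimension six; see \cite{CD} for that model in lower dimensions.

Less is known about the \emph{FK-Ising model}. Panis \cite{Pan} constructed its \emph{incipient infinite cluster} (IIC) in dimensions $d\geq3$. Van Engelenburg, Garban, Panis and Severo \cite{EGPS} then showed that its upper critical dimension is $6$. They found the order of the one-arm probability and of the volume tail when $d>6$, found it up to logarithmic factors when $d=6$, and proved that the one-arm exponent is not mean-field when $d=4,5$. These results do not describe the shape of a large cluster. The difficulty is that connection probabilities of three or more points are not spin correlations, that edges are dependent, and that there is no small parameter.

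In this paper we identify the scaling limit of large clusters and of the IIC in the whole range $d\geq 6$.

\subsection{Definition of the model}
Write $|\cdot|$ for the supremum norm, $|\cdot|_2$ for the Euclidean norm, $\Lambda_R=[-R,R]^d\cap\Z^d$ and $\Lambda_R(x)=x+\Lambda_R$. On a finite graph, the free FK-Ising measure gives a set $\omega$ of open edges a weight proportional to $(e^{2\beta}-1)^{|\omega|}2^{k(\omega)}$, where $k(\omega)$ is the number of clusters. Let $\phi=\phi_{\beta_c}$ be its infinite-volume limit on $\Z^d$ at the critical point \cite{Gri}, and let $\Cl$ be the cluster of $0$. Set
\[
G(x)=\phi[0\lr x]=\langle\sigma_0\sigma_x\rangle_{\beta_c},\qquad
\tau_k(x_1,\dots,x_k)=\phi[x_1\lr\cdots\lr x_k],\qquad \theta(N)=\phi[0\lr\partial\Lambda_N].
\]
The IIC measure is the weak limit $\phi^\infty=\lim_{|y|\to\infty}\phi[\,\cdot\mid0\lr y]$ of \cite[Theorem~1.1]{Pan}.

Our results involve the constant $A=A(d)>0$ for which
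\begin{equation}\label{eq:A}
G(x)\sim A|x|_2^{2-d}\qquad(|x|\to\infty).
\end{equation}
In large dimensions \eqref{eq:A} is due to Sakai \cite{Sak}. We include a derivation for $d\geq6$ in Section~\ref{sec:mix}.

\subsection{Connectivity functions}
A \emph{cubic tree} is a tree with labelled leaves whose other vertices have degree three. For distinct $x_1,\dots,x_k\in\R^d$, let
\[
I_k(x_1,\dots,x_k)=\sum_{\T}\int\prod_{uv\in \T}|w_u-w_v|_2^{2-d}\,\dd w .
\]
The sum is over cubic trees with $k$ leaves. The leaves are placed at $x_1,\dots,x_k$ and the other $k-2$ vertices are integrated over $\R^d$.

\begin{Thm}\label{thm:kpoint}
Let $d\geq6$. For every $k\geq3$ and all distinct $x_1,\dots,x_k\in\R^d$, as $N\to\infty$,
\[
\tau_k(\lfloor Nx_1\rfloor,\dots,\lfloor Nx_k\rfloor)\sim V(N)^{k-2}A^{2k-3}N^{(4-d)k+d-6}\,I_k(x_1,\dots,x_k).
\]
Here $V(N)=V(d)$ is a positive constant if $d>6$, and
\begin{equation}\label{eq:V6}
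V(N)=(2\pi^6A^3\log N)^{-1/2}\qquad\text{if }d=6.
\end{equation}
\end{Thm}
We call $V$ the \emph{vertex factor}. Like the amplitude of the susceptibility in \cite{Pan}, it measures how likely neighbouring infinite structures are to avoid each other. Formula \eqref{eq:V6} agrees with the one-loop prediction of the cubic field theory of the Potts model \cite{Amit} at $q=2$.

\subsection{Scaling limit of large clusters and of the IIC}
Let $\N_x$ be the canonical measure of super-Brownian motion started at $x$, let $\N=\N_0$, and let $\X$ be the total occupation measure; see \cite{LG}. We normalise so that $u(x)=\N_x[1-e^{-\X(f)}]$ solves $\frac12\Delta u=\frac12u^2-f$. Let $a_d=\Gamma(\frac d2-1)/(2\pi^{d/2})$, so that $a_d|x|_2^{2-d}$ is the Green function of Brownian motion. Then
\begin{equation}\label{eq:SBM}
\N\Big[\prod_{i=1}^m\X(f_i)\Big]=a_d^{2m-1}\int I_{m+1}(0,x_1,\dots,x_m)\prod_{i=1}^m f_i(x_i)\,\dd x_i .
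\end{equation}
Let $\X^\infty$ be the occupation measure of \emph{infinite canonical} super-Brownian motion \cite{Eva,Hof}. It is the sum of a Poisson family of measures with intensity $\int_0^\infty\N_{B_t}\dd t$, where $B$ is a Brownian motion from $0$. Its moments are given by the same tree integrals, with one more leaf whose edge has weight $1$.

Set $\alpha=A/a_d$ and
\[
v_N=\alpha^2V(N)N^4,\qquad p_N=\frac1{\alpha V(N)N^2},\qquad \X_N=\frac1{v_N}\sum_{x\in\Cl}\delta_{x/N}.
\]
We use the vague topology on measures.

\begin{Thm}\label{thm:SBM}
Let $d\geq6$.
\begin{enumerate}
\item[$(i)$] For every continuous compactly supported $f\geq0$ and every bounded continuous $F$,
\[
\lim_{N\to\infty}p_N^{-1}\phi[\X_N(f)F(\X_N)]=\N[\X(f)F(\X)].
\]
\item[$(ii)$] Under the IIC measure $\phi^\infty$, the measure $\X_N$ converges in law to $\X^\infty$.
\end{enumerate}
\end{Thm}

Let $c_d=\N[\X(\R^d\setminus[-1,1]^d)>0]\in(0,\infty)$.

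\begin{Thm}\label{thm:arm}
Let $d\geq6$. Then
\[
\theta(N)\sim c_d\,p_N,\qquad \phi[|\Cl|\geq m]\sim\Big(\frac{2}{\pi V(m^{1/4})\,m}\Big)^{1/2}.
\]
In particular, when $d=6$,
\[
\theta(N)\sim c_6\sqrt{A/2}\;\frac{(\log N)^{1/2}}{N^{2}},\qquad
\phi[|\Cl|\geq m]\sim2^{1/4}\pi A^{3/4}\,\frac{(\log m)^{1/4}}{m^{1/2}} .
\]
\end{Thm}
By \cite{EGPS}, $\theta(N)$ is polynomially larger than $N^{-2}$ when $d=4,5$, so the condition $d\geq 6$ cannot be relaxed.

\paragraph{Strategy of proof.}
We use the backbone expansion of \cite{ABF} on a graph of maximal degree three, where backbones are self-avoiding and reversible. Coupling it with the FK-Ising model writes $\tau_k$ as a sum over embedded trees, with an avoidance constraint at each branch point. Section~\ref{sec:mix} upgrades the mixing property of Aizenman and Duminil-Copin \cite{ADC} to a polynomial rate for the two ends of a backbone. Section~\ref{sec:diag} deduces a Feynman rule: every diagram with distant vertices factorises, with a factor $V_\ell$ per vertex when the constraints are imposed over $\ell$ steps.

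When $d=6$, the decrement of $V_\ell$ is itself a diagram, namely a triangle. This gives the flow equation $\dd V_\ell/\dd\log\ell\approx-\frac12\pi^6A^3V_\ell^3$, which we justify in Section~\ref{sec:flow}. Extracting a logarithm from such a flow is in the spirit of \cite{Law,Hut}. The main theorems are proved in Section~\ref{sec:main}.

\subsection{Open problems}
Our convergence concerns the mass of the cluster and not its intrinsic geometry.
\begin{Question} For $d\geq6$, prove convergence of the graph metric and of the random walk on the IIC.\end{Question}
\begin{Question} For $d=6$, describe the clusters in the near-critical window, on both sides of $\beta_c$.\end{Question}

\section{The backbone representation}\label{sec:back}
From now on $d\geq6$. Constants $c,C$ and those implicit in $\lesssim$ and $O(\cdot)$ may depend on $d$ and on the diagram under consideration. Put $\langle x\rangle=1+|x|$, $g(x)=\langle x\rangle^{2-d}$ and $g_n(x)=g(x)e^{-c|x|/\sqrt n}$, where $c$ may decrease from line to line. We often use the elementary bounds
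\begin{gather}
\textstyle\sum_xg_n(x)\lesssim n,\qquad g_n*g\lesssim ng,\qquad g*g(x)\lesssim\langle x\rangle^{4-d},\qquad g_n*g*g\lesssim\log 2n,\label{eq:conv}\\
g(p-x)g(x-q)\lesssim g(p-q)\big(g(p-x)+g(x-q)\big).\label{eq:visit}
\end{gather}

\subsection{Known results}
Besides the Griffiths and FKG inequalities, we use three results.
\begin{enumerate}
\item[\textbf{(A)}] \cite[Section~1.2]{DP}. One has $G\asymp g$. If $\beta<\beta_c$ and $n=1/(\beta_c-\beta)$, then $\langle\sigma_0\sigma_x\rangle_\beta\lesssim g_n(x)$, and some set $S_\beta\ni0$ of diameter $O(\sqrt n)$ satisfies
\[
\beta\sum_{x\in S_\beta,\ y\notin S_\beta,\ x\sim y}\langle\sigma_0\sigma_x\rangle_{S_\beta,\beta}\leq\tfrac12 .
\]
With \cite[Proposition~5.9]{ADC}, this gives $G(x+u)=G(x)(1+O(|u|/|x|))$ for $|u|\leq|x|/2$.
\item[\textbf{(B)}] \cite[Theorem~6.4]{ADC}. Let $\mathbf P^{xy}$ be the critical random current measure with sources $x,y$. There are $q>1$ and $\delta_n\to0$ with the following property. If $x\in\Lambda_n$, $y,y'\notin\Lambda_{n^q}$, and the events $\mathcal E,\mathcal F$ depend on the edges inside $\Lambda_n$ and outside $\Lambda_{n^q}$ respectively, then
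\[
|\mathbf P^{xy}[\mathcal E\cap\mathcal F]-\mathbf P^{xy}[\mathcal E]\mathbf P^{xy}[\mathcal F]|\leq\delta_n,\qquad|\mathbf P^{xy}[\mathcal E]-\mathbf P^{xy'}[\mathcal E]|\leq\delta_n .
\]
\item[\textbf{(C)}] \cite{EGPS}. One has $\theta(N)\lesssim N^{-2}$ if $d>6$, and $\theta(N)\lesssim N^{-2}\log N$ if $d=6$.
\end{enumerate}

\subsection{Definition and main properties}
We use a classical decoration, as in \cite{Fis}. Replace each site $x$ by a path of \emph{nodes} $x^0,\dots,x^{2d}$, and attach the $i$-th lattice edge at $x$ to $x^i$. The resulting graph $\GG$ has maximal degree three. We identify $x$ with the leaf $x^0$, called a \emph{terminal}.

Put $t_e=\tanh\beta_c$ on lattice edges and $t_e=1$ on the new edges, and let $t(S)=\prod_{e\in S}t_e$. For $H\subset\GG$, let $\langle\cdot\rangle_H$ and $\phi_H$ be the free Ising and FK-Ising measures with couplings $\operatorname{artanh}t_e$. The new edges have infinite coupling, so on $\GG$ we recover the original models. Distances between nodes, and the arguments of $G$ and $g$, refer to the underlying sites. Paths are self-avoiding, $|S|$ is the number of nodes of $S$, and $H\setminus S$ is obtained by deleting these nodes.

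Let $Z_H$ be the sum of $t(\eta)$ over the even subgraphs $\eta$ of $H$. For a finite subgraph $S\subset H$, define
\[
\rho^H(S)=t(S)\,Z_{H\setminus S}/Z_H ,
\]
as a limit along boxes. Set $\rho^H(S)=0$ if $S\not\subset H$, and $\rho=\rho^\GG$. These weights have three basic properties.
\begin{enumerate}
\item[$(i)$] $\rho^H(S\cup S')=\rho^H(S)\rho^{H\setminus S}(S')$ if $S$ and $S'$ have no common node.
\item[$(ii)$] $Z_{H\setminus S}/Z_H$ increases when $H$ or $\beta$ decreases. Indeed, its inverse is the expectation of $\prod(1+t_{uv}\sigma_u\sigma_v)$ over the edges touching $S$, in the graph without these edges, and Griffiths' inequality applies.
\item[$(iii)$] $\sum_{\gamma:a\to b}\rho^H(\gamma)\leq\langle\sigma_a\sigma_b\rangle_H\leq G(a-b)$. The first bound is an equality if $a$ and $b$ have degree at most two in $H$.
\end{enumerate}
To see $(iii)$, let $\mathbf P^{ab}_H$ be the law proportional to $t(\eta)$ on subgraphs whose odd nodes are $a$ and $b$. The high-temperature expansion gives
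\begin{equation}\label{eq:HT}
\rho^H(\gamma)=\langle\sigma_a\sigma_b\rangle_H\,\mathbf P^{ab}_H[\text{the component of $a$ is }\gamma].
\end{equation}
All other nodes have degree $0$ or $2$ in $\eta$, so the component is a path as soon as $a$ and $b$ have degree one in $\eta$. On $\GG$, the lattice edges of $\eta$ are the odd edges of a current with sources at the sites of $a$ and $b$, and they determine $\eta$. Hence \textbf{(B)} applies to $\mathbf P^{ab}=\mathbf P^{ab}_\GG$.

If $\tanh\beta=e^{-1/n}\tanh\beta_c$, then $(ii)$ shows that $\rho^H(\gamma)e^{-|\gamma|/n}$ is at most the weight of $\gamma$ at $\beta$. So \textbf{(A)} gives
\begin{equation}\label{eq:kill}
\sum_{\gamma:a\to b}\rho^H(\gamma)e^{-|\gamma|/n}\lesssim g_n(a-b)\qquad(n\geq1).
\end{equation}

\paragraph{The chain rule.} Cut a subgraph into a bounded number of segments at marked nodes. By $(i)$, $(iii)$ and \eqref{eq:kill}, its total weight is at most a constant times a product of one factor $g$ per segment. This factor improves to $g_n$ if the segment has $O(n)$ nodes or carries a factor $e^{-|\gamma|/n}$. If the segment has at least $j$ nodes, we may mark one more node and replace $g$ by $j^{-1}g*g$. We call all these bounds the \emph{chain rule}.

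In particular, the paths from $a$ to $b$ that leave $\Lambda_R$ have weight $O(R^{3-d})$ as $R\to\infty$, uniformly in the volume. This justifies passing to infinite volume in $(iii)$ and in the identities below.

\begin{Lem}[Locality]\label{lem:loc}
$(i)$ If $a,b$ have degree at most two in $H$, then for every set of nodes $U$,
\[
\sum_{\gamma:a\to b}|\rho^H(\gamma)-\rho^{H\setminus U}(\gamma)|\lesssim\sum_{u\in U}g(a-u)g(u-b).
\]
$(ii)$ If $S,S'$ are at distance $D\geq2$, then $\rho(S\cup S')=\rho(S)\rho(S')\exp\big(O(|S||S'|D^{4-2d})\big)$.
\end{Lem}
\begin{proof}
We have $\rho^{H\setminus U}\geq\rho^H$ on paths avoiding $U$, while the total mass of $\rho^{H\setminus U}$ is at most that of $\rho^H$. The sum in $(i)$ is thus at most twice the $\rho^H$-weight of the paths meeting $U$, which the chain rule bounds.

For $(ii)$, delete the edges touching $S'$ one by one. Deleting $uv$ from the current graph $H$ divides $Z_H$ by $1+t_{uv}\langle\sigma_u\sigma_v\rangle_{H-uv}$. By $(i)$, this correlation changes by $O(|S|D^{4-2d})$ if $S$ is deleted as well.
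\end{proof}

\begin{Lem}[Confinement]\label{lem:conf}
For all $H$, $a$, $n\geq1$ and $R>0$ there is a family $\Pi$ of paths from $a$, contained in $\Lambda_R(a)$, such that $\sum_{P\in\Pi}\rho^H(P)\lesssim e^{-cR/\sqrt n}$, and every path from $a$ that leaves $\Lambda_R(a)$ within $n$ nodes begins with an element of $\Pi$.
\end{Lem}
\begin{proof}
Take $\beta$ as in \eqref{eq:kill}, and $k=\lfloor R/(1+\operatorname{diam}S_\beta)\rfloor$. If $k=0$, let $\Pi$ consist of the one-node path. Otherwise cut a path into pieces, each of which runs until it exits the translate of $S_\beta$ based at its first site. By $(ii)$, $(iii)$ and \textbf{(A)}, the possible values of one piece, together with its exit edge, have total weight at most $1/2$ at $\beta$, in any subgraph. Let $\Pi$ consist of the concatenations of $k$ pieces with at most $n$ nodes in all. Their weight at $\beta$ is $O(2^{-k})$, and their weight at $\beta_c$ is at most $e$ times larger.
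\end{proof}

\subsection{Coupling with the FK-Ising model}
Take $\eta\sim\mathbf P^{ab}_H$ and open every other edge independently with probability $t_e$. The result has law $\phi_H[\,\cdot\mid a\lr b]$. The same procedure without sources gives $\phi_H$. See \cite{GJ,LW} and \cite[Theorem~3.2]{ADTW}.

Let $\phi_{H,\gamma}$ be the law under which $\gamma$ is open, the other edges touching $\gamma$ are open independently with probabilities $t_e$, and the rest has law $\phi_{H\setminus\gamma}$. By \eqref{eq:HT}, for every event $\mathcal E$,
\begin{equation}\label{eq:coupling}
\phi_H[\mathcal E,\ a\lr b]\geq\sum_{\gamma:a\to b}\rho^H(\gamma)\,\phi_{H,\gamma}[\mathcal E],
\end{equation}
with equality if $a,b$ have degree at most two in $H$.

A \emph{skeleton} is a finite subgraph $T$ whose leaves are terminals. Let $H_T$ be $\GG$ with the edges of $T$ removed. Every node of $T$ has degree at most one in $H_T$, so no path of $H_T$ passes through $T$. Let $\phi_T$ be the law under which $T$ is open and the rest has law $\phi_{H_T}$. A pendant edge is open independently with probability $t_e$, so \eqref{eq:coupling} gives the following identity. If each of $a,b$ is a terminal or a node of $T$, then
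\begin{equation}\label{eq:add}
\rho(T)\,\phi_T[\mathcal E,\ a\lr b\text{ in }H_T]=\sum_{\gamma:a\to b\text{ in }H_T}\rho(T\cup\gamma)\,\phi_{T\cup\gamma}[\mathcal E].
\end{equation}

\section{Polynomial mixing of the backbone}\label{sec:mix}
Call an integer $j\geq2$ \emph{good} if the paths with $j$ nodes starting in the site $0$ have total weight at most $C_0$. The paths with at most $2n$ nodes have weight $O(n)$, so for a suitable $C_0$ every interval $[n,2n]$, $n\geq2$, contains a good integer.

Fix a good $j$. A \emph{joint} is one of these paths, or the one-node path $o=(0^0)$. The measure $\mu(J)=\rho(J)$ on joints has bounded mass, and $\mu(o)=1$. For $|y|\geq4j$, set
\[
\Gamma_y(J,J')=\frac{1}{\rho(J\cup(J'+y))}\sum_\gamma\rho(\gamma),
\]
where $\gamma$ begins with $J$ and ends with $J'+y$ traversed backwards. This is a bounded combination of correlations $\langle\sigma_a\sigma_{a'}\rangle_{\GG\setminus(J\cup(J'+y))}$, with $a,a'$ adjacent to the last nodes of the two joints. Hence
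\[
\Gamma_y\lesssim G(y),\qquad\Gamma_y(J,J')=\Gamma_{-y}(J',J),\qquad\Gamma_y(o,o)=G(y).
\]
By \eqref{eq:HT}, $\mu(J)\Gamma_y(J,o)/G(y)$ is the probability of a local event. By \textbf{(B)}, the limit
\[
h(J)=\lim_{|y|\to\infty}\Gamma_y(J,o)/G(y)
\]
exists. It satisfies $h\lesssim1$ and $h(o)=1$.

\begin{Prop}\label{prop:mix}
There is $C_1$ such that, for every good $j$ and every $|y|\geq j^{C_1}$,
\[
\big\|\Gamma_y/G(y)-h\otimes h\big\|_{L^2(\mu\otimes\mu)}\lesssim j^{-1/3}.
\]
\end{Prop}

The proof iterates an approximate renewal equation. Let $L\geq j^{10}$, $n=L^2$, $R=L(\log L)^3$ and $\kappa=e^{1/n}-1$. For $J'\neq o$ and $\sqrt L\leq|x|\leq R$, put
\[
Q_x(J,J')=\frac{\kappa}{\rho(J)\rho(J')}\sum_Pe^{-|P|/n}\rho\big(J\,P\,(J'+x)\big),
\]
where the sum is over the $P$ for which this concatenation is a path. Put $Q_x(J,J')=0$ in all other cases. By Lemma~\ref{lem:loc}$(ii)$ and \eqref{eq:kill}, $Q_x\lesssim g_n(x)/n$.

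\begin{Lem}\label{lem:renew}
If $|y|\geq10R$, then, up to an error of norm $O(G(y)j^{-1}\log L)$ in $L^1(\mu\otimes\mu)$,
\begin{equation}\label{eq:renew}
\Gamma_y(J,J'')=\sum_x\int Q_x(J,J')\,\Gamma_{y-x}(J',J'')\,\dd\mu(J').
\end{equation}
\end{Lem}
\begin{proof}
By Lemma~\ref{lem:loc}$(ii)$, up to a negligible relative error, $\mu(J)\mu(J'')\Gamma_y(J,J'')$ is the total weight of the paths $\gamma$ with the prescribed ends. Draw $i\geq1$ with probability $\kappa e^{-i/n}$, and write the beginning of $\gamma$ as $\gamma'=J\,P\,(J'+x)$, with $|P|=i$ and $|J'|=j$.

On both sides of \eqref{eq:renew} we discard the terms where $i>n(\log L)^2$ or $\gamma'$ leaves $\Lambda_R$. By \eqref{eq:kill} and Lemma~\ref{lem:conf}, they weigh $O(G(y)/L)$. This also takes care of the paths $\gamma$ that are too short to be decomposed. The terms with $|x|<\sqrt L$ weigh at most $CG(y)n^{-1}\sum_{|x|<\sqrt L}g(x)\lesssim G(y)/L$.

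In the remaining terms, Lemma~\ref{lem:loc}$(ii)$ gives $\rho(\gamma'\cup(J''+y))=\rho(\gamma')\rho(J'')(1+O(1/L))$. The rest of $\gamma$ lives in $\GG\setminus(\gamma'\cup(J''+y))$. Let $p$ be the last node of $\gamma'$. By Lemma~\ref{lem:loc}$(i)$, the sum over the rest of $\gamma$ equals
\[
\Gamma_{y-x}(J',J'')+O\Big(G(y)\sum_{u\in J\cup P}g(u-p)\Big).
\]
The segment from $u$ to $p$ has at least $j$ nodes. By the chain rule, the total error is therefore at most a constant times
\[
G(y)\cdot\frac1n\sum_ug_n(u)\cdot\frac1j(g_n*g_n*g)(0)\lesssim G(y)\,\frac{\log L}{j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop:mix}}]
We may assume that $j$ is large. Let $N=(j+1)^q$ and $L=N^{10}$. Let $\mathfrak m$ be the measure $\mu(J')g_n(x)/n$ on pairs $(x,J')$ with $|x|\leq R$. It has bounded mass. Define
\[
Mf(J)=\sum_x\int\big(Q_x(J,J')-h(J)Q_x(o,J')\big)f(x,J')\,\dd\mu(J').
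\]

\emph{Step 1: the norm of $M:L^2(\mathfrak m)\to L^2(\mu)$ tends to $0$ as $j\to\infty$.}
The kernel of $M$ is bounded, so $M:L^1\to L^\infty$ has bounded norm. By the Riesz--Thorin theorem, it suffices to show that the norm of $M:L^\infty\to L^1$ tends to $0$. Since $Mf(o)=0$, it suffices in turn to bound $\int_{\mathcal E}Mf\,\dd\mu$, where $0\leq f\leq1$ and $\mathcal E$ is a set of joints with $j$ nodes and a common first node $a$.

We sum over the last node $b$ of $J'+x$ and use \eqref{eq:HT}. This gives
\[
\int_{\mathcal E}Mf\,\dd\mu=\kappa\sum_bG(b)\Big(\mathbf E^{ab}[\mathds 1_{\mathcal E}F]-\mathbf E^{0b}[F]\int_{\mathcal E}h\,\dd\mu\Big).
\]
Here $\mathcal E$ also denotes the local event that the component of $a$ begins with a joint of $\mathcal E$. The function $F$ equals $e^{-|P|/n}f(x,J')$ if the component is a path ending with $J'+x$, where $\sqrt L\leq|x|\leq R$, and $0$ otherwise.

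Define $F'$ like $F$, but follow the component from $b$ only until it reaches $\Lambda_{N+1}$, and use the number of nodes met in place of $|P|$. Then $F'$ depends on the edges outside $\Lambda_N$, so $\mathbf E^{ab}[F']=\mathbf E^{0b}[F']$. By the chain rule, the expected number of nodes before the last visit to $\Lambda_{N+1}$ is at most $C\sum_{u\in\Lambda_{N+1}}g*g(u)\lesssim N^4$. Replacing $F$ by $F'$ thus costs $O(N^4/n)$.

By \textbf{(B)}, the bracket is then $o(1)$, uniformly in $b$, $f$ and $\mathcal E$. By \eqref{eq:kill}, the term indexed by $b$ is also $O(g_n(b)/n)$. Since $n^{-1}\sum_b\min(\varepsilon g(b),g_n(b))\to0$ as $\varepsilon\to0$, uniformly in $n$, Step 1 follows.

\emph{Step 2: iteration.}
Let $X_y=\Gamma_y/G(y)$, and let $e(r)=\sup_{|y|\geq r}\|X_y-h\otimes h\|_2$. Take $|y|\geq L^2$. In \eqref{eq:renew} we may replace $G(y-x)$ by $G(y)$, by \textbf{(A)}. Subtract $h(J)$ times the same identity for $J=o$. We get
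\begin{equation}\label{eq:contract}
X_y(J,J'')-h(J)X_y(o,J'')=M\big[(x,J')\mapsto X_{y-x}(J',J'')\big](J)+\text{error}.
\end{equation}
The error is bounded pointwise and is $O(j^{-1}\log j)$ in $L^1$, so it is $O(j^{-1/3})$ in $L^2$.

Taking $J''=o$ and $|y|\to\infty$ shows that $\|Mh\|_2\lesssim j^{-1/3}$. We may therefore subtract $h(J')h(J'')$ inside $M$ in \eqref{eq:contract}. By Step 1,
\[
\|X_y-h\otimes X_y(o,\cdot)\|_2\leq o(1)\,e(|y|-R)+Cj^{-1/3}.
\]
Apply this to $-y$ and restrict to $J''=o$. We obtain the same bound for $\|X_y(o,\cdot)-h\|_2$. Hence $e(r)\leq\frac12e(r-R)+Cj^{-1/3}$ for $r\geq L^2$. As $e$ is bounded and $L^2/R\geq j$, iteration gives $e(2L^2)\lesssim j^{-1/3}$.
\end{proof}

\begin{Coro}\label{cor:G}
The asymptotics \eqref{eq:A} hold.
\end{Coro}
\begin{proof}
For large $L$, choose a good $j\asymp L^{c_0}$, with $c_0$ so small that $j^{C_1+10}\leq L$. Put $p(x)=\int Q_x(o,J')h(J')\dd\mu(J')$. Lemma~\ref{lem:renew} with $J=J''=o$ and Proposition~\ref{prop:mix} give
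\[
G(y)=(p*G)(y)+O(L^{-c}G(y))\qquad(|y|\geq10R).
\]
Letting $|y|\to\infty$ shows that $p$ has mass $1+O(L^{-c})$. We may thus normalise $p$ and average it over the lattice symmetries. Since $p\lesssim g_n/n$, its second moment is of order $L^2$ and its third moment is $O(L^3)$.

Let $\psi\in C_c^\infty(\R^d\setminus\{0\})$ and $r=L^{1+c/4}$. Summing the last display against $\psi(y/r)$ and using Taylor's formula, we find
\begin{equation}\label{eq:harm}
r^{-2}\sum_yG(y)(\Delta\psi)(y/r)=O(L^{-c}r^2/L^2+L/r)=O(L^{-c/4}).
\end{equation}
By \textbf{(A)}, the functions $r^{d-2}G(r\,\cdot)$ have locally uniform subsequential limits on $\R^d\setminus\{0\}$, which are comparable to $|x|^{2-d}$. They are harmonic by \eqref{eq:harm}, so each has the form $A|x|_2^{2-d}$ with $A>0$.

Finally, let $\chi\in C_c^\infty(\R^d)$ equal $1$ near $0$, and let $\Phi(r)=r^{-2}\sum_yG(y)(\Delta\chi)(y/r)$. Applying \eqref{eq:harm} to $\chi-\chi(\cdot/s)$ shows that $\Phi(r)-\Phi(sr)$ is polynomially small in $r$, uniformly in $s\in[1,2]$. So $\Phi$ converges, and its limit determines $A$.
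\end{proof}

\section{Factorisation of diagrams}\label{sec:diag}
\subsection{A Feynman rule}
\begin{Def}
A \emph{diagram} $\D$ is a finite connected simple graph whose vertices are leaves or \emph{branch points} of degree three. The edges at each branch point are labelled $1,2,3$.

Let $w=(w_v)$ be sites indexed by the vertices. An \emph{embedding} $T$ at $w$ sends each leaf $v$ to the terminal $w_v$, each branch point $v$ to a node of the site $w_v$, and the edges to paths that meet only at common endpoints. We identify vertices and edges with their images, and view $T$ as a skeleton.

For a branch point $v$ and $\ell\geq1$, the \emph{window} $W_v$ consists of the first $\lfloor\ell\rfloor$ interior nodes of edge $1$ at $v$, or of all of them if there are fewer. Let $E_v^\ell$ be the event that $W_v$ is not connected in $H_T$ to edge $3$ at $v$. Put
\[
E^\ell=\bigcap_vE_v^\ell,\qquad G(\D,w)=\prod_{uv\in\D}G(w_u-w_v).
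\]
\end{Def}
By the chain rule, $\sum_T\rho(T)\lesssim G(\D,w)$. We say that $w$ is \emph{$D$-separated} if all its mutual distances are at least $D$.

\begin{Prop}\label{prop:feyn}
There is a bounded non-increasing function $\ell\mapsto V_\ell\geq0$ with the following property. If $\D$ has $m$ branch points, $w$ is $D$-separated and $1\leq\ell\leq D^2$, then
\[
\sum_T\rho(T)\phi_T[E^\ell]=\Big(V_\ell^m+O\big((\ell/D^2)^c\big)\Big)G(\D,w).
\]
\end{Prop}
\begin{proof}
Let $n\in[\ell,D^2]$ be an integer and $\varepsilon=(\ell/n)^c+(n/D^2)^c$. We prove the formula with error $O(\varepsilon)$ and with a bounded constant $V_{\ell,n}$ that does not depend on $\D$ or $w$. This suffices. Indeed, taking $m=1$ and $D\to\infty$ shows that $V_{\ell,n}=V_\ell+O((\ell/n)^c)$, where $V_\ell$ is the limit of the normalised sum. This limit is non-increasing in $\ell$. One then takes $n\approx\sqrt\ell\, D$.

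We may assume that $\ell/n$ and $n/D^2$ are small. Put $r=(\ell n)^{1/4}$ and $R=(nD^2)^{1/4}$.

\emph{Step 1: stars.}
For each branch point $v$ and each edge at $v$, draw an independent uniform integer in $(n,2n]$. The initial piece of the edge with this many nodes after $v$ is an \emph{arm}, and its last node is a \emph{tip}. The three arms form the \emph{star} $S_v$. The remaining parts of the edges are called \emph{links}. Let $\nu=n^{-3}\rho$ be the corresponding measure on stars centred in a given site. It has bounded mass, by the chain rule.

Call $S_v$ \emph{regular} if $S_v\subset\Lambda_R(w_v)$, $W_v\subset\Lambda_{r/2}(w_v)$, and its tips lie outside $\Lambda_r(w_v)$. We have Lemma~\ref{lem:conf} and the bound $n^{-1}\sum_{x\in\Lambda_r}g(x)\lesssim r^2/n$. They show that irregular stars have $\nu$-measure $O(\varepsilon)$. They also show that embeddings whose stars are undefined or irregular weigh $O(\varepsilon)G(\D,w)$. We discard both.

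Regular stars are far apart, so $\rho(\bigcup_vS_v)=(1+O(\varepsilon))\prod_v\rho(S_v)$ by Lemma~\ref{lem:loc}$(ii)$. Given the stars, the links weigh $O(G(\D,w))$. By \eqref{eq:visit}, requiring a link with ends $p,p'$ to visit the site $x$ multiplies this bound by $C(g(x-p)+g(x-p'))$.

\emph{Step 2: the events $E_v^\ell$.}
Let $H_{S_v}$ be $\GG$ without the edges of $S_v$, and let $\psi(S_v)$ be the $\phi_{H_{S_v}}$-probability that $W_v$ is not connected to arm $3$. Let $U_v$ consist of the tips of $S_v$ and the nodes of $T\setminus S_v$. We claim that
\begin{equation}\label{eq:FKfact}
\Big|\phi_T[E^\ell]-\prod_v\psi(S_v)\Big|\lesssim\sum_v\sum_{a\in W_v}\sum_{a'\in U_v}g(a-a').
\end{equation}
First, $H_T$ is obtained from $H_{S_v}$ by deleting edges between nodes of $U_v$. In the increasing coupling that explores the cluster of $U_v$ in the larger configuration, the two configurations agree outside this cluster. Hence $|\phi_T[E_v^\ell]-\psi(S_v)|\leq\phi[W_v\lr U_v]$.

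Second, let $E'$ be the intersection of the other events $E_{v'}^\ell$, and $W'$ the union of their windows. The covariance of $E_v^\ell$ and $E'$ is non-negative by the FKG inequality. For an upper bound we argue as in \cite{BHK}. Condition on the cluster of $W_v$ in $H_T$, which determines $E_v^\ell$. If it avoids $W'$, the cluster of $W'$ is sampled in a smaller graph, so the conditional probability that $E'$ fails is at most the unconditional one. The covariance is thus at most $\phi[W_v\lr W']$. Induction on the number of events proves \eqref{eq:FKfact}.

Each $a\in W_v$ is at distance at least $r/2$ from all tips and leaves, and at least $D/2$ from the other stars. By Step 1 and \eqref{eq:conv}, the right side of \eqref{eq:FKfact} contributes at most $C\ell(r^{4-d}+nD^{2-d})G(\D,w)\lesssim\varepsilon G(\D,w)$.

\emph{Step 3: the links.}
Choose a good $j\asymp n^{c_0}$, depending only on $n$, with $j^{C_1+1}\leq\sqrt n$. The joint of an arm is formed by its last $j$ nodes, and the joint of a leaf is $o$.

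Sum over the links one at a time. Consider a link between joints $J,J'$ with last nodes $p,p'$. By Lemma~\ref{lem:loc}$(i)$, we may replace the sum over this link by $\Gamma(J,J')$. The error, relative to the factor $G$ of this edge, is at most $C\sum_x(g(x-p)+g(x-p'))$. Here $x$ runs over the stars and the links not yet summed, with $J\cup J'$ removed.

We average $\sum_xg(x-p)$ using Step 1 and the chain rule. If $p$ is a tip, the contributions are as follows.
\begin{itemize}
\item The arm of $p$ gives $O(j^{-1}\log n)$, as in Lemma~\ref{lem:renew}.
\item The other two arms of its star give $O(n^{-1}(g_n*g_n*g)(0))=O(n^{-1}\log n)$.
\item For another tip $p''$ of this star, the term $g*g(p-p'')$ coming from the link at $p''$ gives $O(n^{-1}\sup g_n*g*g)=O(n^{-1}\log n)$.
\item All other terms give $O(D^{4-d})$.
\end{itemize}
If $p$ is a leaf, only the last type occurs. All these errors are $O(n^{-c})=O(\varepsilon)$.

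Under $\nu$, the joint of a given arm is the translate of $J$ by $x$ with weight at most $C\mu(J)g_n(x-w_v)/n$. To see this, factor out $\rho(J)$ and apply the chain rule to the rest. The two ends of a link never lie in the same star. So Proposition~\ref{prop:mix} and \textbf{(A)} allow us to replace each $\Gamma(J,J')$ by $h(J)h(J')G(w_u-w_v)$, where $uv$ is the corresponding edge, at relative cost $O(j^{-1/3}+R/D)$.

The sum now factorises over the stars. After restoring the irregular stars, each gives
\[
V_{\ell,n}=\int\psi(S)\,h(J_1)h(J_2)h(J_3)\,\dd\nu(S),
\]
where $J_1,J_2,J_3$ are the joints of $S$.
\end{proof}

\subsection{Connections between distinct edges}
Let $e\neq e'$ be edges of an embedding, with interior nodes $a\in e$ and $a'\in e'$. The pair $(a,a')$ is \emph{$\ell$-distant} unless $e,e'$ share a branch point and both nodes are within $\ell$ steps of it along their edges. Let $B^\ell_{e,e'}$ be the event that some $\ell$-distant pair is connected in $H_T$.

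\begin{Lem}\label{lem:ear}
Let $\D$ have $m$ branch points, and let $w$ be $D$-separated. Let the endpoints of $e$ be at distance at most $R$, and let $K$ be large with $K^3\leq\ell\leq D^2$. Put $\ell_0=\ell/K^3$. Put $\Theta=\log(R^2/\ell_0)$ if $d=6$, and $\Theta=\ell_0^{-1/2}$ if $d>6$. Then
\begin{align}
\sum_T\rho(T)\phi_T[E^\ell\cap B^\ell_{e,e'}]&\lesssim\big(V_{\ell_0}^{m+2}\Theta+K^{-c}(1+\Theta)\big)G(\D,w),\label{eq:ear1}\\
\sum_T\rho(T)\sum_{(a,a')\ \ell\text{-distant}}g(a-a')&\lesssim(1+\Theta)\,G(\D,w).\label{eq:ear2}
\end{align}
The pairs with $|a-a'|\leq\sqrt\ell/K$ contribute $O(G(\D,w)/K)$ to \eqref{eq:ear2}.
\end{Lem}
\begin{proof}
Orient $e$ and $e'$ away from their common branch point, or arbitrarily if there is none. On $B^\ell_{e,e'}$, choose a cluster of $H_T$ containing a distant pair, and let $a,a'$ be its last nodes on $e,e'$. This pair is distant too.

By \eqref{eq:add} we may add a path from $a$ to $a'$. This gives an embedding of a diagram $\D^+$ with two more branch points. At each of them, give the label $3$ to the new path and the label $1$ to the forward edge. The event $E^{\ell_0}$ holds for the new embedding: at $a,a'$ because they are last, and at the old branch points because $E^\ell$ held.

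Let $x,x'$ be the sites of $a,a'$. For $e=pq$, write $\pi_e(x)=g(p-x)g(x-q)/g(p-q)$, identifying vertices with their sites. By the chain rule, the contribution of $(x,x')$ to either sum is at most a constant times
\[
G(\D,w)\,\pi_e(x)\,g(x-x')\,\pi_{e'}(x').
\]
We have $\pi_e(x)\lesssim g(x-p)+g(x-q)$, and $\pi_e(x)\lesssim R^{d-2}|x-p|^{4-2d}$ if $|x-p|\geq2R$. Put $D_0=\sqrt\ell/K$ and $D_1=\sqrt{\ell/K}$. We distinguish three regions.

$\bullet$ \emph{The positions of $\D^+$ are $D_0$-separated.} Summing over $x'$ gives $\sum_{p'\in e'}g*g(x-p')$, over the two endpoints $p'$ of $e'$. Summing over $x$ then gives $O(\Theta)$. For \eqref{eq:ear1}, Proposition~\ref{prop:feyn} provides the extra factor $V_{\ell_0}^{m+2}+O(K^{-c})$.

$\bullet$ \emph{Both $x,x'$ lie within $D_1$ of a branch point $v$ common to $e,e'$.} Since the pair is distant, one of the segments from $v$ to $a,a'$ has more than $\ell$ nodes. The chain rule gives $\ell^{-1}\sum_{x\in\Lambda_{D_1}}(g*g(x))^2\lesssim D_1^2/\ell=1/K$.

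$\bullet$ \emph{The rest.} We bound $\sum g(p-x)g(x-x')g(x'-p')$ for endpoints $p$ of $e$ and $p'$ of $e'$. If $p=p'$, one of $x,x'$ is at distance at least $D_1$ from $p$.

Suppose first that $|x-x'|\leq D_0$. Using $g*(g\mathds 1_{\Lambda_{D_0}})\lesssim D_0^2g$, we get $O(D_0^2D^{4-d})$ if $p\neq p'$, and $O(D_0^2D_1^{4-d})$ if $p=p'$. Otherwise, by symmetry, $x$ is within $D_0$ of a vertex $v$. Summing first over $x'$, we get $O(D_0^2D^{4-d})$ if $p'\neq v$, $O(D_0^4D^{2-d})$ if $p'=v\neq p$, and $O(D_0^2D_1^{4-d})$ if $p=p'=v$. Each of these is $O(1/K)$.

The pairs with $|a-a'|<D_0$ lie in the last two regions, and the same bounds cover $|a-a'|=D_0$.
\end{proof}

\subsection{Expansion of the connectivity functions}
\begin{Lem}\label{lem:tree}
Each cubic tree $\T$ with $k$ leaves can be labelled as a diagram so that, for all distinct sites $x_1,\dots,x_k$,
\begin{equation}\label{eq:tree}
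\tau_k(x_1,\dots,x_k)=\sum_\T\sum_w\sum_T\rho(T)\,\phi_T[F_T],
\end{equation}
where the leaves are at $x_1,\dots,x_k$. For every $\ell\geq1$, the events $F_T$ satisfy $F_T\subset E^\ell$ and $E^\ell\setminus F_T\subset\bigcup_{e\neq e'}B^\ell_{e,e'}$.
\end{Lem}
\begin{proof}
Use \eqref{eq:coupling} to expose a path $T_2$ from $x_1$ to $x_2$. Suppose that $T_{i-1}$ has been built. Order its nodes path by path, and along each path away from $x_1$. The terminal $x_i$ is connected to $T_{i-1}$ if and only if there is a first node $v$ of $T_{i-1}$ connected to $x_i$ in $H_{T_{i-1}}$. Sum over $v$, and use \eqref{eq:add} to add a path from $v$ to $x_i$. This defines $T_i$.

Every embedding $T=T_k$ of every cubic tree arises exactly once. Let $F_T$ be the event that each $v$ is indeed first at its stage. This proves \eqref{eq:tree}. At $v$, give the label $1$ to the edge towards $x_1$, and the label $3$ to the edge towards $x_i$. The nodes of edge $1$ precede $v$ and those of edge $2$ follow it. In particular $F_T\subset E^\ell$.

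Suppose now that $E^\ell$ holds and no $B^\ell_{e,e'}$ occurs. Consider the subtree that hangs from $v$ through edge $3$. A connection in $H_T$ from this subtree to the rest of $T$ must join edge $3$ to another edge at $v$, within $\ell$ steps of $v$. By $E_v^\ell$, that edge is edge $2$. Its nodes are leaves of $H_{T_{i-1}}$, so the connection goes no further. Thus $v$ is first, and $F_T$ holds.
\end{proof}

\section{The vertex factor}\label{sec:flow}
\begin{Prop}\label{prop:V}
If $d>6$, then $V_\ell$ has a positive limit $V(d)$. If $d=6$, then $V_\ell\sim(\pi^6A^3\log\ell)^{-1/2}$.
\end{Prop}
\begin{proof}
\emph{Step 1: a lower bound.} By the Cauchy--Schwarz inequality,
\[
\sum_{x,y\in\Lambda_N}\tau_3(0,x,y)\geq\frac{\phi[|\Cl\cap\Lambda_N\setminus\Lambda_{N/2}|]^2}{\theta(N/2)}\gtrsim\frac{N^4}{\theta(N/2)} .
\]
Apply Lemma~\ref{lem:tree}, Proposition~\ref{prop:feyn} with $\ell=N$ and $D=N^{3/4}$, and Lemma~\ref{lem:power} with $K=N^{1/4}$. They bound the left side by $C(V_N+N^{-c})N^6$. By \textbf{(C)}, $V_\ell\gtrsim1$ if $d>6$, which settles that case. From now on $d=6$, and we have $V_\ell\gtrsim1/\log\ell$.

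\emph{Step 2: the decrement is a triangle.}
Let $\ell<\ell'$. Consider the diagram with one branch point $v$, placed in the site $0$, and let its leaves $y_1,y_2,y_3$ tend to infinity together with their mutual distances. Then $V_\ell-V_{\ell'}$ is the limit of the weight of $E^\ell\setminus E^{\ell'}$, divided by $\prod_iG(y_i)$.

On this event, let $u_1$ be the node of edge $1$ closest to $v$ that is connected to edge $3$. Let $u_3$ be the node of edge $3$ closest to $v$ that is connected to $u_1$. Adding a path from $u_1$ to $u_3$ by \eqref{eq:add}, we get a triangle with three legs. Its sides are $s_1=vu_1$, $s_3=vu_3$ and $s_2=u_1u_3$. The edges labelled $1$ and $3$ are taken to be $(s_1,s_3)$ at $v$, $(s_1,s_2)$ at $u_1$, and $(s_3,s_2)$ at $u_3$. Let $x,x'$ be the sites of $u_1,u_3$. We obtain
\begin{equation}\label{eq:decr}
V_\ell-V_{\ell'}=\lim\frac1{\prod_iG(y_i)}\sum_{x,x'}\sum_T\rho(T)\,\mathds 1\{s_1\text{ has more than $\ell$ and at most $\ell'$ steps}\}\,\phi_T[F].
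\end{equation}
Here $F$ is the event that, in $H_T$, the side $s_1$ is not connected to $s_2$, to $s_3$ or to the leg at $u_3$, and $s_3$ is not connected to $s_2$. For every $\ell_1\geq 1$,
\begin{equation}\label{eq:F}
F\subset E^{\ell_1},\qquad E^{\ell_1}\setminus F\subset\bigcup_{e\in\{s_1,s_3\},\ e'\neq e}B^{\ell_1}_{e,e'} .
\end{equation}
In the limit, $G(\D,w)/\prod_iG(y_i)$ becomes $Y(x,x')=G(x)G(x')G(x-x')$. The limit commutes with the sums, because $x$ stays bounded and the points $x'$ within $|y_3|/2$ of $y_3$ contribute $O(|y_3|^{-2})$.

\emph{Step 3: $V_\ell\to0$.}
Suppose that $V_\ell\geq V_\infty>0$ for all $\ell$. Fix a large $K$. For large $r$, take $\ell=\ell_1=r^2/K$ and $\ell'=Kr^2$. Keep the $(x,x')$ with $|x|,|x'|,|x-x'|\in[r,3r]$, over which $\sum Y\asymp1$. By Proposition~\ref{prop:feyn}, $E^\ell$ has weight at least $\frac12V_\infty^3G(\D,w)$.

Choose $r_0$ so that $G\leq\frac12$ outside $\Lambda_{r_0}$, and consider the distant pairs involved in \eqref{eq:F}. Discard $T$ if the length condition in \eqref{eq:decr} fails, if one of these pairs is within distance $r_0$, or if the sum of $g(a-a')$ over these pairs exceeds $K$. By the chain rule, Lemma~\ref{lem:ear} and Markov's inequality, the discarded weight is $O(K^{-1}\log K)G(\D,w)$. For the other $T$, the FKG inequality gives
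\[
\phi_T[F]\geq\phi_T[E^\ell]\prod_{(a,a')}\big(1-G(a-a')\big)\geq e^{-CK}\phi_T[E^\ell].
\]
If $K$ is large enough, $V_\ell-V_{\ell'}$ is therefore bounded below uniformly in $r$. This is absurd.

\emph{Step 4: the flow equation.}
Write $U(\lambda)=V_{e^\lambda}$ and $\vartheta=\pi^6A^3/2$. Let $s$ be large with $10s\leq\min(\lambda,\xi)$, and put $\bar U=U(\lambda-5s)$. We claim that
\begin{equation}\label{eq:flow}
U(\lambda)-U(\lambda+\xi)=(\vartheta+o(1))\,\xi\,U(\lambda-s)^3+O\big(s\bar U^3+\xi^2\bar U^5+\xi^2e^{-cs}\big),
\end{equation}
where $o(1)\to0$ as $s\to\infty$. Apply \eqref{eq:decr} with $\ell=r^2=e^\lambda$ and $\ell'=r'^2=e^{\lambda+\xi}$, and let $K=e^s$. Call $x'$ \emph{typical} if $|x|/K\leq|x'|\leq K|x|$ and $|x-x'|\geq|x|/K$.

$\bullet$ The region $|x|<r/K$ contributes at most $C\ell^{-1}\sum_{|x|<r/K}(g*g(x))^2\lesssim K^{-2}$. The region $|x|>Kr'$ contributes at most $C\sum_{|x|>Kr'}g_{\ell'}(x)\,g*g(x)\lesssim K^{-2}$. For the other $x$, the atypical $x'$ contribute $O(\xi K^{-2})$.

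$\bullet$ Let $x'$ be typical, with $|x|\in[r/K,Kr]$ or $|x|\in[r'/K,Kr']$. These positions are $(r/K^2)$-separated and $\sum Y\lesssim s$. By \eqref{eq:F} with $\ell_1=\ell/K^5$ and Proposition~\ref{prop:feyn}, they contribute $O(s(\bar U^3+K^{-c}))$.

$\bullet$ Let $x'$ be typical, with $Kr<|x|<r'/K$. These positions are $r$-separated. By the chain rule, the length condition fails with relative weight $O(K^{-2})$. Use \eqref{eq:F} with $\ell_1=\ell/K$, Proposition~\ref{prop:feyn}, and Lemma~\ref{lem:ear}, in which $\Theta\lesssim\xi$. The contribution is
\[
\Big(U(\lambda-s)^3+O\big(\xi\bar U^5+\xi K^{-c}\big)\Big)\sum Y(x,x').
\]
In $\R^6$ one has $|\cdot|_2^{-4}*|\cdot|_2^{-4}=\pi^3|\cdot|_2^{-2}$, and the unit sphere has area $\pi^3$. By \eqref{eq:A},
\[
\sum Y=(\pi^6A^3+o(1))\log\frac{r'}{K^2r}=(\vartheta+o(1))(\xi-4s).
\]
This proves \eqref{eq:flow}.

\emph{Step 5: integration.}
Take $\xi=U(\lambda)^{-1}$ and $s=U(\lambda)^{-1/2}$. By Steps 1 and 3, $s\to\infty$ and $s\lesssim\sqrt\lambda$, so \eqref{eq:flow} applies for large $\lambda$. There are arbitrarily large $\lambda$ with $U(\lambda-5s)\leq2U(\lambda)$. Otherwise $U$ would decay like $e^{-c\sqrt\lambda}$, contradicting Step 1.

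Let $\lambda_0$ be such a value, and set $\lambda_{i+1}=\lambda_i+U(\lambda_i)^{-1}$. Write $s_i=U(\lambda_i)^{-1/2}$. If $U(\lambda_i-5s_i)\leq2U(\lambda_i)$, then \eqref{eq:flow} gives $U(\lambda_i)-U(\lambda_{i+1})=O(U(\lambda_i)^2)$. In particular $\lambda_{i+1}-5s_{i+1}\geq\lambda_i$, and
\[
U(\lambda_{i+1}-5s_{i+1})\leq U(\lambda_i)=\big(1+O(U(\lambda_i))\big)U(\lambda_{i+1}).
\]
The condition thus propagates, and $U(\lambda_i-5s_i)\sim U(\lambda_i)$. Now \eqref{eq:flow} reads $U(\lambda_i)-U(\lambda_{i+1})\sim\vartheta U(\lambda_i)^2$, that is,
\[
U(\lambda_{i+1})^{-2}-U(\lambda_i)^{-2}\sim2\vartheta(\lambda_{i+1}-\lambda_i).
\]
Summing over $i$ and using monotonicity, we get $U(\lambda)^{-2}\sim2\vartheta\lambda$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}
\begin{proof}[Proof of Theorem \textup{\ref{thm:kpoint}}]
Let $K=\exp(\sqrt{\log N})$. Call $w$ \emph{regular} if all its mutual distances lie in $[N/K,NK]$. Apply Lemma~\ref{lem:tree}, Proposition~\ref{prop:feyn} and Lemma~\ref{lem:ear} with $D=N/K$, $R=NK$ and $\ell=N^2/K^3$.

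By Proposition~\ref{prop:V}, both $V_\ell$ and $V_{\ell_0}$ are asymptotic to $V(N)$. Moreover $V(N)^2\Theta\to0$, since $\Theta\lesssim\sqrt{\log N}$ when $d=6$. Finally, $K^{-c}$ is smaller than every power of $1/\log N$. Hence, uniformly in regular $w$,
\begin{equation}\label{eq:regular}
\sum_T\rho(T)\phi_T[F_T]=(1+o(1))\,V(N)^{k-2}\,G(\T,w).
\end{equation}
By the chain rule and Lemma~\ref{lem:power}, the irregular $w$ are negligible in \eqref{eq:tree}. By \eqref{eq:A}, the sum of $G(\T,w)$ over regular $w$ is a Riemann sum for the integral in $I_k$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:SBM}}]
$(i)$ Let $f_1,\dots,f_m$ be continuous and compactly supported. Sum \eqref{eq:tree} for $\tau_{m+1}(0,x_1,\dots,x_m)$ against $\prod_if_i(x_i/N)$. Terms with coinciding points are of lower order. Use \eqref{eq:regular} and Lemma~\ref{lem:power} again. There are $m-1$ branch points and $2m-1$ edges, and $V(N)^{m-1}(\alpha N^2)^{2m-1}=p_Nv_N^m$. By \eqref{eq:SBM},
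\[
p_N^{-1}\phi\Big[\prod_{i=1}^m\X_N(f_i)\Big]\longrightarrow\N\Big[\prod_{i=1}^m\X(f_i)\Big]\qquad(m\geq1).
\]
There are at most $2^mm!$ trees. Integrating from the leaves, each contributes at most $C^m$ if the $f_i$ are taken from a fixed finite family. So the finite measure $\X(f)\,\dd\N$ is determined by its moments, and the method of moments gives $(i)$.

$(ii)$ We first check that
\begin{equation}\label{eq:IIC}
\phi^\infty[x_1,\dots,x_m\in\Cl]=\lim_{|y|\to\infty}\tau_{m+2}(0,y,x_1,\dots,x_m)/G(y).
\end{equation}
For connections inside $\Lambda_R$ this is the definition of $\phi^\infty$. Suppose that $0\lr y$, and that $0$ is connected to $x$ but not inside $\Lambda_R$. Then the tree exposed in Lemma~\ref{lem:tree} for $0,y,x$ meets $\partial\Lambda_R$ between $0$ and $x$. For large $R$, as $|y|\to\infty$, the chain rule bounds the conditional probability of this event by $C\sum_{u\in\partial\Lambda_R}g(u)\,g*g(u)\lesssim R^{5-d}$. This proves \eqref{eq:IIC}.

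Estimate \eqref{eq:regular} remains valid, uniformly in large $y$, if distances to $y$ are ignored in the definition of regularity. Indeed, Lemma~\ref{lem:ear} needs a bound on only one of the two edges. There are now $m$ branch points and $2m$ edges not ending at $y$, and $V(N)^m(\alpha N^2)^{2m}=v_N^m$. By Lemma~\ref{lem:power}, the moments of $\X_N$ under $\phi^\infty$ converge to those of $\X^\infty$. They determine its law, as in $(i)$.
\end{proof}

To prove Theorem~\ref{thm:arm} we must show that long clusters are not thin. As in \cite{KN}, this leads to a recursion for $\theta$.

\begin{Lem}\label{lem:thin}
Let $0<\eta\leq\frac14$ and $\delta>0$, and put $\mathcal A=\Lambda_N\setminus\Lambda_{(1-3\eta)N}$. There is $\varepsilon>0$ such that, for all large $N$, the event $\mathcal S=\{|\Cl\cap\mathcal A|\leq\varepsilon v_N\}$ satisfies
\[
\phi[0\lr\partial\Lambda_N,\ \mathcal S]\leq\delta\,\theta(\eta N/2).
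\]
\end{Lem}
\begin{proof}
Order $\partial\Lambda_N$, sum over its first point $x$ connected to $0$, and expose a path $\gamma$ from $0$ to $x$ by \eqref{eq:coupling}. Fix a path $P\subset\Lambda_{(1-\eta)N}$ from $0$. We claim that the paths $\gamma$ beginning with $P$ contribute at most
\begin{equation}\label{eq:SL}
C\rho(P)\,\phi_{\GG,P}[\mathcal S]\,\theta(\eta N/2).
\end{equation}
Let $a$ be the node of $\gamma$ after $P$. The point $x$ is also the first point of $\partial\Lambda_N$ connected to $a$ in $\GG\setminus P$. Sum over $x$ and the rest of $\gamma$, using \eqref{eq:coupling} in $\GG\setminus P$. As $\mathcal S$ is decreasing, we get at most $\rho(P)\phi_{\GG,P}[\mathcal S,\ a\lr\partial\Lambda_N\text{ in }\GG\setminus P]$. The FKG inequality then gives \eqref{eq:SL}.

Let $n=\lfloor\eta'N^2\rfloor$ with $\eta'$ small, and let $\gamma^*$ be the part of $\gamma$ before it first leaves $\Lambda_{(1-\eta)N}$. There are two cases.

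$\bullet$ \emph{The path $\gamma^*$ ends with $n$ nodes in $\mathcal A$.} Average over the $n$ initial pieces $P$ ending at these nodes. By \eqref{eq:SL} and \eqref{eq:coupling}, the contribution is at most
\[
Cn^{-1}\phi\big[|\Cl\cap\mathcal A|\mathds 1_{\mathcal S}\big]\,\theta(\eta N/2).
\]
Since $p_Nv_N=\alpha N^2$, Theorem~\ref{thm:SBM}$(i)$ shows that $\limsup_NN^{-2}\phi[|\Cl\cap\mathcal A|\mathds 1_{\mathcal S}]$ tends to $0$ with $\varepsilon$.

$\bullet$ \emph{Otherwise}, $\gamma^*$ contains a stretch of at most $n$ nodes with diameter at least $\eta N$. Choose $u$ uniformly among the $n$ nodes preceding this stretch, or take $u=0$ if there are fewer than $n$. From $u$, the path $\gamma^*$ leaves $\Lambda_{\eta N/3}(u)$ within $2n$ nodes. Let $P$ be the path up to $u$, followed by the piece given by Lemma~\ref{lem:conf}. By \eqref{eq:SL}, the contribution is at most
\[
C\Big(1+\frac1n\sum_{u\in\Lambda_N}g(u)\Big)e^{-c\eta N/\sqrt n}\,\theta(\eta N/2)\lesssim\frac{e^{-c\eta/\sqrt{\eta'}}}{\eta'}\,\theta(\eta N/2).
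\]
Choose first $\eta'$ and then $\varepsilon$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:arm}}]
By Markov's inequality, $\phi[\mathcal S^c]\lesssim p_N/\varepsilon$. Lemma~\ref{lem:thin} with $\eta=1/4$ and $\delta=1/100$ gives $\theta(N)\leq Cp_N+\theta(N/8)/100$ for large $N$. Since $p_{N/8}/p_N\to64$, we deduce that $\theta(N)\lesssim p_N$.

By scaling, $\N[\X(\R^d\setminus[-s,s]^d)>0]=c_ds^{-2}$. For small $\eta$, Lemma~\ref{lem:thin} and Theorem~\ref{thm:SBM}$(i)$ thus give
\[
\limsup_{N\to\infty}\theta(N)/p_N\leq c_d(1-4\eta)^{-2}+C\delta\eta^{-2}.
\]
Let $\delta\to0$ and then $\eta\to0$. Conversely, if $f\geq0$ is supported outside $[-1,1]^d$, then $\theta(N)\geq\phi[\X_N(f)>0]$. So $\liminf\theta(N)/p_N\geq\N[\X(f)>0]$, and the supremum of the right side over $f$ is $c_d$. This proves that $\theta(N)\sim c_dp_N$.

For fixed $M$, the cluster leaves $\Lambda_{MN}$ with probability $O(p_N/M^2)$ when $N$ is large. Theorem~\ref{thm:SBM}$(i)$ therefore gives $\phi[|\Cl|\geq v_N]\sim p_N\N[\X(\R^d)\geq1]$. Our normalisation gives $\N[1-e^{-\lambda\X(\R^d)}]=\sqrt{2\lambda}$, so $\N[\X(\R^d)\geq t]=\sqrt{2/(\pi t)}$. It remains to note that $p_N=(V(N)v_N)^{-1/2}$, that $v_{N+1}\sim v_N$, and that $V(N)\sim V(v_N^{1/4})$. The formulas for $d=6$ follow from \eqref{eq:V6} and $a_6=1/(2\pi^3)$.
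\end{proof}

\appendix
\section{A power-counting estimate}
Let $\T$ be a cubic tree and $2\leq K\leq N$. Call $w$ regular if its mutual distances lie in $[N/K,NK]$. We sum $G(\T,w)$ over the positions of the branch points, in one of three settings.
\begin{enumerate}
\item[$(a)$] The leaves are at $\lfloor Nx_i\rfloor$, for fixed distinct $x_i\in\R^d$.
\item[$(b)$] One leaf is at $0$ and the others are summed over $\Lambda_{CN}$.
\item[$(c)$] As in $(b)$, except that a second leaf is fixed at $y$. We divide by $G(y)$, let $|y|\to\infty$, and ignore distances to $y$ in the definition of regularity.
\end{enumerate}
Let $N^s$ be the product of a factor $N^d$ for each summed point and a factor $N^{2-d}$ for each edge not ending at $y$.

\begin{Lem}\label{lem:power}
In each setting the sum is $O(N^s)$, and the irregular $w$ contribute $O(K^{-c}N^s)$.
\end{Lem}
\begin{proof}
In $(c)$, let $v$ be the branch point adjacent to $y$. The rest of the tree decays like $|w_v|^{4-2d}$, so the region $|w_v-y|\leq|y|/2$ vanishes in the limit. Elsewhere $G(w_v-y)/G(y)$ is bounded and tends to $1$. So this edge gets weight $1$.

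After rescaling, the sums are at most $CN^s$ times the corresponding integrals of the product $\prod_{e=uv}|w_u-w_v|^{-a_e}$, with $a_e=d-2$. These integrals are finite for all exponents $a_e\in(d/2,d)$. To see this, root the tree at a fixed leaf and integrate from the other leaves. By induction, a subtree not containing $y$ gives a function that decays like $|w|^{-a_e}$, where $e$ is its top edge. This function is locally bounded, except in setting $(a)$ for singularities of order less than $d$ at the leaves of the subtree. The product of two such functions is integrable, which closes the induction. A subtree containing $y$ gives a bounded function.

If some rescaled distance exceeds $M$, then some edge is longer than $cM$. Lowering its exponent slightly gains a factor $M^{-c}$. If all distances are at most $M$, the set where two points are within $2/K$ of each other has measure $O(K^{-d}M^C)$. H\"older's inequality, with all exponents raised slightly, bounds its contribution by $C(K^{-d}M^C)^c$. Taking for $M$ a small power of $K$ concludes the proof.
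\end{proof}

\end{document}
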